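\documentclass[11pt]{article}

\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{booktabs}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\maj}{\operatorname{maj}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Tight Bounds for Exact Maximum Flow and Gomory--Hu Trees\\ in Random-Order Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider exact minimum $s$-$t$ cuts and maximum flows in a simple undirected $n$-vertex graph whose edges are read once, in uniformly \emph{random} order. When the order is adversarial, a single pass requires $\Omega(n^2)$ bits of space.

Two ways around this barrier are known. Ding et al.\ [ITCS 2025] compute the \emph{global} minimum cut in one random-order pass with $\Ot(n)$ space. Kenneth-Mordoch and Krauthgamer [STOC 2026] compute minimum cuts for all pairs with $\Ot(n^{3/2})$ space, but they use two passes and do not produce a flow. For one random-order pass, no subquadratic bound was known even for the value of a single minimum $s$-$t$ cut.

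We show that the space complexity of this problem is $n^{3/2}$, up to polylogarithmic factors. One random-order pass and $\Ot(n^{3/2})$ space suffice to build a Gomory--Hu tree, and also to output a maximum set of edge-disjoint paths between two given vertices. Conversely, $\Omega(n^{3/2})$ bits are needed just to report the number of these paths. More generally, the space complexity for cuts and flows of value at most $w$ is $\widetilde{\Theta}(n\sqrt{w})$.
\end{abstract}

\section{Introduction}

Finding a minimum cut between two vertices, together with a flow that certifies it, is one of the basic tasks of graph algorithms. We study it in the streaming model, where the edges of a simple undirected graph $G=(V,E)$ on $n$ vertices arrive one at a time and the goal is to use far less memory than the $\Theta(n^2)$ needed to store $G$. We write $\lambda_G(s,t)$ for the value of a minimum $s$-$t$ cut, which is also the maximum number of edge-disjoint $s$-$t$ paths. (A word of space holds $O(\log n)$ bits, and $\Ot$ hides factors polylogarithmic in $n$.)

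If the order of the edges is adversarial, one pass gives a $(1+\epsilon)$-approximation to every cut in $\Ot(n/\epsilon^2)$ space \cite{AGM12}. Exact answers are much more expensive: Zelke's lower bound shows that they need $\Omega(n^2)$ bits \cite{Zelke11}. One response is to allow a second pass. The algorithm of Rubinstein et al.\ \cite{RSW18} then finds a minimum $s$-$t$ cut in $\Ot(n^{5/3})$ space, as observed in \cite{ACK19}. Kenneth-Mordoch and Krauthgamer recently reduced the space to $\Ot(n^{3/2})$ and handled all pairs at once \cite{KK26}. Both algorithms return cuts but not flows. Van den Brand et al.\ compute flows, even in directed graphs with capacities, in $\Ot(n^{3/2})$ space and $\Ot(\sqrt n)$ passes \cite{BSW26}.

The other response is to insist on one pass but assume that the edges of the (still arbitrary) graph arrive in a uniformly random order. Ding et al.\ showed that $\Ot(n)$ space then suffices for the exact \emph{global} minimum cut \cite{DGL25}. Their algorithm relies on the fact that only $O(n)$ edges lie in non-singleton cuts of nearly minimum value. Nothing like this holds for $s$-$t$ cuts, and to our knowledge it was open whether any one-pass algorithm computes $\lambda_G(s,t)$ in $o(n^2)$ space in random order. Table~\ref{table} collects these results.

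\begin{table}[t]
\centering
\small
\begin{tabular}{lllll}
\toprule
 & \textbf{Order} & \textbf{Passes} & \textbf{Output} & \textbf{Space}\\
\midrule
Zelke \cite{Zelke11} & adversarial & 1 & minimum cut & $\Omega(n^2)$\\
Rubinstein et al.\ \cite{RSW18} & adversarial & 2 & $s$-$t$ cut & $\Ot(n^{5/3})$\\
Kenneth-Mordoch, Krauthgamer \cite{KK26} & adversarial & 2 & cuts for all pairs & $\Ot(n^{3/2})$\\
van den Brand et al.\ \cite{BSW26} & adversarial & $\Ot(\sqrt n)$ & $s$-$t$ flow & $\Ot(n^{3/2})$\\
Ding et al.\ \cite{DGL25} & random & 1 & global minimum cut & $\Ot(n)$\\
\textbf{Theorem \ref{thm:tree}} & random & \textbf{1} & \textbf{cuts for all pairs} & $\Ot(n^{3/2})$\\
\textbf{Theorem \ref{thm:flow}} & random & \textbf{1} & \textbf{$s$-$t$ flow} & $\Ot(n^{3/2})$\\
\textbf{Theorem \ref{thm:lower}} & random & \textbf{1} & \textbf{value $\lambda_G(s,t)$} & $\Omega(n^{3/2})$\\
\bottomrule
\end{tabular}
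\caption{Streaming bounds for exact cuts and flows in simple graphs. The algorithm of \cite{KK26} also allows deletions. That of \cite{BSW26} also allows directions, capacities and costs, and it reports a high-accuracy flow edge by edge during its last pass.}
\label{table}
\end{table}

We determine the space complexity of the problem up to polylogarithmic factors. Our results take a threshold $1\le w\le n$ on the cut values of interest. A simple graph always has $\lambda_G(s,t)<n$, so $w=n$ is the unrestricted problem.

\begin{theorem}[Cuts]\label{thm:tree}
There is a randomized algorithm that makes one pass over a random-order stream of a simple graph $G$, uses $O(n\sqrt w\log n)$ words, and outputs a weighted tree on $V$. With probability at least $1-n^{-7}$, the following holds for all pairs $s,t$, where $f$ is a lightest edge on the tree path from $s$ to $t$.
\begin{itemize}
\item If $\lambda_G(s,t)\le w$, then $f$ has weight $\lambda_G(s,t)$, and deleting $f$ splits $V$ into a minimum $s$-$t$ cut of $G$.
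\item If $\lambda_G(s,t)>w$, then $f$ has weight more than $w$.
\end{itemize}
In particular, a Gomory--Hu tree of $G$ can be computed with $O(n^{3/2}\log n)$ words.
\end{theorem}

\begin{theorem}[Flows]\label{thm:flow}
There is a randomized algorithm that, given two vertices $s,t$, makes one pass over a random-order stream of a simple graph $G$, uses $O(n\sqrt{w+\log n}\,\log^2 n)$ words, and with probability at least $1-n^{-7}$ outputs $\min\{w,\lambda_G(s,t)\}$ edge-disjoint $s$-$t$ paths of $G$.
\end{theorem}

\begin{theorem}[Lower Bound]\label{thm:lower}
There is a constant $w_0$ such that the following holds for $w_0\le w\le n$. Suppose that a one-pass algorithm outputs $\lambda_G(s,t)$ with probability at least $2/3$, over its coins and a uniformly random order, on every simple $n$-vertex graph with $\lambda_G(s,t)\le w$. Then it uses $\Omega(n\sqrt w)$ bits of space.
\end{theorem}

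Thus random order saves a factor of about $\sqrt n$ over adversarial order, and no more. Within the random-order model, $s$-$t$ cuts are harder than global cuts by about the same factor. Both of our algorithms spend polylogarithmic time per edge and polynomial time after the pass. Their space bounds hold for every order, and they do not need to know the number of edges.

\paragraph*{Related Work}
The sparse certificates of Nagamochi and Ibaraki \cite{NI92} can be built in one pass, and they preserve all cuts of value at most $w$ with $O(nw)$ edges. Abboud, Krauthgamer and Trabelsi \cite{AKT22} showed, using expander decompositions, that $\Ot(n\sqrt w)$ edges suffice offline to preserve the \emph{friendly} cuts. These are the cuts in which every vertex has a constant fraction of its neighbors on its own side. Kenneth-Mordoch and Krauthgamer \cite{KK26} showed that such a sparsifier, together with the vertex degrees, determines minimum cuts for all pairs. We use their star transform in Lemma~\ref{lem:star}.

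For global minimum cut, two adversarial passes suffice in $\Ot(n)$ space \cite{RSW18,AD21}. Apers et al.\ \cite{AEG22} introduced \emph{star contraction}, in which every vertex is merged into a neighbor from a small random set. They combined it with sparse certificates to obtain cut-query algorithms and a one-pass algorithm for random \emph{vertex} arrivals. For $s$-$t$ cuts in weighted graphs, $p$ adversarial passes require $\Omega(n^2/p^5)$ space \cite{ACK19}.

\paragraph*{Overview of Techniques}
We let the part of the stream seen so far define a test, and we store only the edges that fail it. This general plan appears in Bernstein's random-order matching algorithm \cite{Bernstein20} and in \cite{DGL25}. Our test is an online form of star contraction. Each endpoint of an arriving edge is replaced by a random earlier neighbor, taken from a set of $\Ot(n/\sqrt w)$ hubs. The edge is stored if the resulting pair of hubs enters a sparse certificate of order $\Ot(w)$. A star contraction need not preserve a minimum $s$-$t$ cut, since many vertices may have half of their neighbors on each side. We ask for much less: each \emph{single} edge of the cut should be caught with constant probability. Random order is needed only to ensure that the early neighbors of a vertex are representative.

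Flows require more, since a maximum flow may have to cross regions in which no edge is important for any small cut. We must store enough of these edges to rule out exponentially many spurious cuts. To do so, each vertex stores extra edges in proportion to the number of its edges that failed the test, and we run the algorithm on $O(\log n)$ nested samples of $G$. A small cut of the stored subgraph is then repaired one sample at a time. Each step moves few vertices, and the repaired cut never costs more than the one we started with. So the errors add up across the samples and do not multiply.

The lower bound uses layered graphs in which the maximum flow saturates $\Omega(n\sqrt w)$ edges, as in \cite{KL98}. We show that after two suitable edges are deleted, the flow value reveals any chosen adjacency between layers. In a random order, the two deletions are almost invisible during the first $99\%$ of the stream.

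\section{Notation and Preliminaries}

All graphs have vertex set $V=\{1,\dots,n\}$ and are simple, unless we say otherwise, and we identify a subgraph with its edge set. We assume that $n$ is larger than a suitable constant. A \emph{cut} is any set $S\subseteq V$. An edge \emph{crosses} $S$ if exactly one of its endpoints is in $S$. We write $\delta_G(S)$ for the number of edges of $G$ that cross $S$, and $\delta_G(S,v)$ for the number of those incident to $v$. An $s$-$t$ cut contains $s$ but not $t$. Symmetric difference is denoted by $\sd$, so $S\sd Y$ is the cut obtained by moving the vertices of $Y$ to the other side.

We use one concentration bound throughout. Its validity for sampling without replacement is due to Hoeffding \cite{Hoeffding63}.

\begin{theorem}[Chernoff]\label{thm:chernoff}
Let $X$ be a sum of independent indicator variables, or the number of marked items in a uniformly random subset of fixed size. Then $\Pr[X<\ex[X]/2]\le \exp(-\ex[X]/8)$.
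\end{theorem}

\paragraph*{Existing Work on Cuts}
We need the theorem of Gomory and Hu in its version for a subset of the vertices; see \cite[Section 15.4]{Schrijver03}.

\begin{lemma}[\cite{GH61}]\label{lem:gh}
Let $G^*$ be a graph with edge capacities whose vertex set contains $V$. With $|V|-1$ maximum flow computations on contractions of $G^*$, one can build a weighted tree on $V$ with the following property. For all $s,t\in V$, any lightest edge on the $s$-$t$ tree path has weight $\lambda_{G^*}(s,t)$, and the component of $s$ after its deletion is $S^*\cap V$ for some minimum $s$-$t$ cut $S^*$ of $G^*$.
\end{lemma}

The next result is used only for Theorem~\ref{thm:flow}. The \emph{$\kappa$-projection} of a cut of $G$ is the set of its crossing edges $xy$ with $\lambda_G(x,y)\ge\kappa$.

\begin{lemma}[\cite{FHHP19}]\label{lem:projections}
For all integers $\kappa,\alpha\ge1$, the cuts of $G$ with value at most $\alpha\kappa$ have at most $n^{2\alpha}$ distinct $\kappa$-projections.
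\end{lemma}

(The lemma is usually stated for $\kappa$ at least the edge connectivity. A smaller $\kappa$ gives the same projections as the edge connectivity itself, so the bound still holds. A disconnected graph can first be made connected by identifying one vertex from each component, which does not change the projections.)

\section{Critical Edges}

In this section we identify the edges that an algorithm should store. Nothing here is random, and $G$ is an arbitrary simple graph. We will later apply the definitions both to the input and to samples of it. Fix an integer $W\ge1$ and set
\[
K=\lceil 200\sqrt W\,\ln n\rceil .
\]

\begin{definition}
The \emph{majority rounding} of a cut $S$ is $\maj_G(S)=S\sd U$, where $U$ is the set of vertices $v$ with $\deg_G(v)>K$ and $\delta_G(S,v)>\deg_G(v)/2$.
\end{definition}

\begin{definition}
An edge of $G$ is \emph{critical} if it crosses $\maj_G(S)$ for some cut $S$ with $\delta_G(S)\le W$. We call such an $S$ a \emph{witness} for the edge.
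\end{definition}

Every vertex of $U$ is incident to more than $K/2$ crossing edges. Hence
\begin{equation}\label{eq:few}
|S\sd\maj_G(S)|\le 4\,\delta_G(S)/K .
\end{equation}

We now show that non-critical edges can be replaced by a summary of linear size. The construction is the star transform of \cite{KK26}, and the proof adapts their argument to our definitions. Let $D$ be any set of edges of $G$. The capacitated graph $G^*_D$ contains every edge of $G\setminus D$ with capacity $1$. For each connected component $C$ of $(V,D)$, it also contains a new \emph{center} vertex, joined to each $v\in C$ by an edge of capacity $\deg_D(v)$.

\begin{lemma}\label{lem:star}
Every cut $S^*$ of $G^*_D$ has capacity at least $\delta_G(S^*\cap V)$. If $D$ contains no critical edge, then $\lambda_{G^*_D}(s,t)=\lambda_G(s,t)$ whenever $\lambda_G(s,t)\le W$.
\end{lemma}

\begin{proof}
The star of a component $C$ contributes to $S^*$ the total $D$-degree of the vertices of $C$ on the side opposite its center. Every edge of $D$ inside $C$ that crosses $S^*\cap V$ has an endpoint among these vertices. This proves the first statement, and with it $\lambda_{G^*_D}(s,t)\ge\lambda_G(s,t)$.

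For the second, let $S$ be a minimum $s$-$t$ cut of $G$ of value at most $W$, and let $M=\maj_G(S)$. No vertex other than $s$ and $t$ has more than half of its edges crossing $S$, because moving it would give a smaller $s$-$t$ cut. Hence $M\setminus S\subseteq\{t\}$ and $S\setminus M\subseteq\{s\}$. No edge of $D$ crosses $M$, so every component $C$ is contained in $M$ or disjoint from it.

Extend $S$ to a cut of $G^*_D$ by placing the center of $C$ on the side of $s$ exactly when $C\subseteq M$. If $C\subseteq M$, the only vertex of $C$ that can be opposite its center is $t$. Otherwise the only such vertex is $s$. In both cases the star of $C$ contributes exactly the number of edges of $D$ inside $C$ that cross $S$. The extended cut therefore has capacity $\delta_G(S)$.
\end{proof}

\section{The Algorithm for Cuts}

\subsection{The Filter}

The core of both algorithms is a \emph{filter}, which decides on arrival whether to keep or discard each edge. We first state its guarantees and derive Theorem~\ref{thm:tree} from them.

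\begin{lemma}\label{lem:filter}
There is a randomized filter with the following properties.
\begin{enumerate}
\item\label{prop:size} For every graph and every order, it keeps $O(n\sqrt W\log n)$ edges, uses $O(n\sqrt W\log n)$ words, and spends polylogarithmic time per edge.
\item\label{prop:critical} If the edges of $G$ arrive in uniformly random order, then with probability at least $1-n^{-8}$ it keeps every critical edge of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Run the filter with $W=w$, and let $D$ be the set of discarded edges. Store the kept edges. Using $O(n)$ more words, maintain the degrees $\deg_D(v)$ and the connected components of $(V,D)$. At the end of the stream these data determine $G^*_D$. We output the tree that Lemma~\ref{lem:gh} gives for $G^*_D$. It can be computed in space linear in the size of $G^*_D$, so Property~\ref{prop:size} gives the space bound.

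By Property~\ref{prop:critical}, we may assume that $D$ has no critical edge. Fix $s,t$, and let $f$ be a lightest edge on their tree path. Its weight is $\lambda_{G^*_D}(s,t)$. By Lemma~\ref{lem:star}, this is always at least $\lambda_G(s,t)$, which settles the case $\lambda_G(s,t)>w$. If $\lambda_G(s,t)\le w$, the weight equals $\lambda_G(s,t)$. Deleting $f$ then gives an $s$-$t$ cut $S^*\cap V$, where $S^*$ has capacity $\lambda_G(s,t)$ in $G^*_D$. By the first part of Lemma~\ref{lem:star}, $S^*\cap V$ is a minimum $s$-$t$ cut of $G$.
\end{proof}

\subsection{Description of the Filter}

\begin{definition}[parameters]\label{dfn:parameters}
With $W$ and $K$ as above, set $z=\lceil n/K\rceil$, $k=\lceil 300\,W\ln n\rceil$ and $R=\lceil 1000\ln n\rceil$.
\end{definition}

If $K\ge n$, the filter simply keeps everything, and Lemma~\ref{lem:filter} is trivial. So we assume $K<n$, which gives $z\le 2n/K$.

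The filter runs $R$ independent \emph{copies} of a test; see Algorithm~\ref{alg:filter}. Before the stream begins, each copy draws two lists $Z^0$ and $Z^1$, each consisting of $z$ independent uniformly random vertices. For a vertex $x$ and $c\in\{0,1\}$, the \emph{hub} $h^c(x)$ is the first entry of $Z^c$ that is among the neighbors of $x$ seen so far. It is undefined if there is no such entry. Hubs change over time, and they take into account all earlier edges, whether kept or discarded.

Consider an arriving edge $uv$ with $u<v$. If $u$ or $v$ has fewer than $K$ earlier edges, then $uv$ is kept and the copies do not test it. Otherwise, its \emph{image} in a copy is the pair $(h^0(u),h^1(v))$, provided both hubs are defined. We use different lists for the two endpoints so that the two hubs are independent. Each copy maintains $k$ forests on the vertices of its lists, as in \cite{NI92}. It \emph{accepts} the edge if the image joins two different components of one of these forests, and it adds the image to the first such forest. The filter keeps the edge if at least one copy accepts it.

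\begin{algorithm2e}[t]
\caption{The filter, on arrival of an edge $uv$ with $u<v$.}
\label{alg:filter}
\DontPrintSemicolon
\eIf{$u$ or $v$ has fewer than $K$ earlier edges}{
  $\mathit{keep}\leftarrow$ true\;
}{
  $\mathit{keep}\leftarrow$ false\;
  \ForEach{copy in which $h^0(u)$ and $h^1(v)$ are defined}{
    \If{$h^0(u)$ and $h^1(v)$ are in different components of one of its $k$ forests}{
      add the edge $(h^0(u),h^1(v))$ to the first such forest\;
      $\mathit{keep}\leftarrow$ true\;
    }
  }
}
update the degrees of $u$ and $v$, and their hubs in every copy\;
\Return $\mathit{keep}$\;
\end{algorithm2e}

\subsection{Analysis}

Fix the order of the stream, and consider a moment at which a vertex $x$ has $i\ge K$ earlier neighbors. A list misses all of them with probability $(1-i/n)^z\le 1/e$. By symmetry, we get the following fact about each of the two hubs of $x$:
\begin{equation}\label{eq:hub}
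\text{each earlier neighbor is the hub with the same probability, which lies in }\Big[\frac{1-1/e}{i},\,\frac1i\Big].
\end{equation}

We first show that a small cut is crossed by few images. This does not need the order to be random.

\begin{lemma}\label{lem:images}
Fix any order, any copy, and any cut $S$ with $\delta_G(S)\le W$. With probability at least $99/100$, fewer than $k$ edges have an image that crosses $S$.
\end{lemma}

\begin{proof}
Suppose that the image of an edge crosses $S$. Then the edge itself crosses $S$, or one of its endpoints $x$ is separated by $S$ from the hub that replaced it. Consider the edge at $x$ that is preceded by exactly $i\ge K$ edges at $x$. By \eqref{eq:hub}, the hub that replaces $x$ in this edge is on the other side from $x$ with probability at most $\delta_G(S,x)/i$. So the expected number of crossing images is at most
\[
\delta_G(S)+\sum_{x\in V}\sum_{i=K}^{n}\frac{\delta_G(S,x)}{i}\;\le\; W+2W\ln n\;\le\;3W\ln n\;\le\;\frac{k}{100}.
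\]
Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:filter}]
We begin with Property~\ref{prop:size}. At most $nK$ edges are kept without being tested. Each copy accepts at most $2zk$ edges, since every acceptance adds an edge to one of $k$ forests on at most $2z$ vertices. The number of kept edges is therefore at most
\[
nK+2Rzk=O\big(nK+nW\log^2 n/K\big)=O(n\sqrt W\log n).
\]
The forests fit in the same space. For each list, we also store the hub of every vertex and the first position of every vertex in the list. This takes $O(Rn)$ words in total and lets us update a hub in constant time. The components of each forest refine those of the previous one, so the first suitable forest can be found by binary search over union-find structures. This gives the time bound.

We turn to Property~\ref{prop:critical}. Before the order is drawn, fix one witness $S$ for each critical edge $uv$. For $x\in\{u,v\}$, let $A_x=S$ if $x\in\maj_G(S)$, and let $A_x=V\setminus S$ otherwise. Since $uv$ crosses $\maj_G(S)$, the sets $A_u$ and $A_v$ are the two sides of $S$. By the definition of the rounding, if $\deg_G(x)>K$ then at least half of the neighbors of $x$ lie in $A_x$.

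Call the order \emph{good} if the following holds for every critical edge, each of its endpoints $x$, and every $i$ with $K\le i<\deg_G(x)$: at least $i/4$ of the first $i$ neighbors of $x$ lie in $A_x$. The first $i$ neighbors form a uniformly random subset of the neighbors. By Theorem~\ref{thm:chernoff}, each of these conditions fails with probability at most $e^{-K/16}\le n^{-12}$. There are at most $n^3$ conditions, so the order is good with probability at least $1-n^{-9}$.

Now fix a good order and a critical edge $uv$, with $u<v$ and witness $S$. We may assume that both endpoints have at least $K$ earlier edges, since otherwise $uv$ is kept. Consider one copy at the moment $uv$ arrives. By \eqref{eq:hub}, each of the events $h^0(u)\in A_u$ and $h^1(v)\in A_v$ has probability at least $(1-1/e)/4$. They depend on different lists, so they are independent. Hence the image of $uv$ exists and crosses $S$ with probability at least $(1-1/e)^2/16>1/50$. By Lemma~\ref{lem:images} and a union bound, with probability at least $1/100$ this happens and, in addition, fewer than $k$ images cross $S$.

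In that case the copy accepts $uv$. Indeed, each image is added to at most one forest, so one of the $k$ forests has no edge crossing $S$. The two hubs are in different components of that forest.

With the order fixed, the copies are independent. So $uv$ is discarded with probability at most $(1-1/100)^R\le n^{-10}$. A union bound over the at most $n^2/2$ critical edges bounds the total failure probability by $n^{-9}+n^{-8}/2\le n^{-8}$.
\end{proof}

\section{The Algorithm for Flows}

The graph $G^*_D$ has artificial vertices and edges, so a flow in it is not a flow in $G$. In this section we store an actual subgraph that contains a maximum flow. We fix the parameters
\[
\kappa=\lceil 512\ln n\rceil,\qquad W=10w+\kappa,\qquad L=\lceil 10\log_2 n\rceil ,
\]
and define $K$ and critical edges from this value of $W$. Note that $K\ge2\kappa$ and $4LW/K\le K$.

\subsection{Padded Subgraphs}

For a graph $\Gamma$, let $b_\Gamma(v)$ be the number of critical edges of $\Gamma$ at $v$.

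\begin{definition}
Let $H$ be a subgraph of $\Gamma$. A vertex is \emph{complete} if $H$ contains all of its edges in $\Gamma$. We say that $H$ is a \emph{padded} subgraph of $\Gamma$ if it contains every critical edge of $\Gamma$, and every incomplete vertex $v$ is incident in $H$ to at least $2b_\Gamma(v)+3K$ non-critical edges of $\Gamma$.
\end{definition}

A padded subgraph stays padded when further edges of $\Gamma$ are added to it. We will prove the following two lemmas, which together imply the theorem.

\begin{lemma}\label{lem:padding}
There is a one-pass algorithm that always uses $O(n\sqrt W\log n)$ words and, given a random-order stream of a graph $\Gamma$, stores a padded subgraph of $\Gamma$ with probability at least $1-2n^{-8}$.
\end{lemma}

Let $G_0=G$, and obtain $G_{j+1}$ from $G_j$ by retaining each edge independently with probability $1/2$.

\begin{lemma}\label{lem:certificate}
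With probability at least $1-(L+1)n^{-8}$ over the choice of $G_1,\dots,G_L$, the following holds for every pair $s,t$ and every subgraph $H\subseteq G$. If $H$ contains all edges at $s$ and at $t$, and contains a padded subgraph of $G_j$ for each $0\le j<L$, then $\lambda_H(s,t)\ge\min\{w,\lambda_G(s,t)\}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
When an edge arrives, toss $L$ coins to decide which of the graphs $G_j$ contain it. For each $0\le j<L$, run the algorithm of Lemma~\ref{lem:padding} on the edges of $G_j$. Conditioned on the tosses, these edges arrive in uniformly random order. Let $H$ consist of all edges stored by these runs, together with all edges at $s$ and $t$. This takes $O(Ln\sqrt W\log n)$ words, as claimed.

With probability at least $1-(3L+1)n^{-8}\ge1-n^{-7}$, all runs succeed and the conclusion of Lemma~\ref{lem:certificate} holds. We then find the required paths by a maximum flow computation in $H$.
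\end{proof}

\subsection{Storing a Padded Subgraph}

The algorithm for Lemma~\ref{lem:padding} runs the filter on $\Gamma$ and stores all kept edges. In addition, each vertex $v$ \emph{claims} some of its edges, and these are stored too. Let $a(v)$ be the number of edges at $v$ kept by the filter so far. After the filter has processed an edge at $v$, the vertex $v$ claims this edge if it has so far claimed fewer than $6(K+a(v))$ edges.

A vertex cannot go back for an edge that it did not claim. The point of the proof is that, in a random order, a vertex with many critical edges sees its share of them early.

\begin{proof}[Proof of Lemma \ref{lem:padding}]
The number of claims is at most $\sum_v6(K+a(v))$, which is $O(n\sqrt W\log n)$ by Property~\ref{prop:size} of Lemma~\ref{lem:filter}.

For a vertex $v$ of degree $d\ge1$, let $\beta=b_\Gamma(v)/d$, and let $c_i$ be the number of critical edges among the first $i$ edges at $v$. We claim that
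\begin{equation}\label{eq:early}
c_i\ge(\beta i-K)/2\qquad\text{for all }v\text{ and all }i\le d,
\end{equation}
except with probability $n^{-8}$. The inequality is trivial if $\beta i\le K$. Otherwise, by Theorem~\ref{thm:chernoff}, it fails with probability at most $e^{-K/8}\le n^{-25}$. A union bound over $v$ and $i$ proves the claim. From now on, assume that \eqref{eq:early} holds and that the filter keeps all critical edges.

Let $v$ be incomplete, and let its $i$th edge be the last one that it does not claim. Let $q$ be the number of edges that $v$ had claimed by then. At that moment $a(v)\ge c_i$, so
\[
q\ge 6(K+c_i)\ge 3K+3\beta i .
\]
Since $q<i$, this also shows that $3\beta<1$. The vertex claims all of its last $d-i$ edges, so its total number of claims is
\[
q+(d-i)\ge 3K+3\beta i+3\beta(d-i)=3K+3b_\Gamma(v).
\]
At most $b_\Gamma(v)$ of the claimed edges are critical, which proves the lemma.
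\end{proof}

\subsection{Analysis}

It remains to prove Lemma~\ref{lem:certificate}. We use two auxiliary lemmas. The first says that a cut of a padded subgraph can be repaired at no cost, provided it is close to a cut that only critical edges cross.

\begin{lemma}\label{lem:repair}
Let $H$ be a padded subgraph of $\Gamma$. Let $S$ and $M$ be cuts such that $|S\sd M|\le K$ and every edge of $\Gamma$ that crosses $M$ is critical. Let $Y$ be the set of incomplete vertices in $S\sd M$. Then
\[
\delta_\Gamma(S\sd Y)+\sum_{v\in Y}\big(b_\Gamma(v)+K\big)\le\delta_H(S).
\]
\end{lemma}

\begin{proof}
The cuts $S\sd Y$ and $M$ agree on all incomplete vertices. An edge of $\Gamma\setminus H$ has two incomplete endpoints. It is also non-critical, so it does not cross $M$, and hence it does not cross $S\sd Y$. Thus $\delta_\Gamma(S\sd Y)=\delta_H(S\sd Y)$.

Passing from $S$ to $S\sd Y$ changes the status of exactly those edges that have one endpoint in $Y$. Fix $v\in Y$, and call an edge $vx\in H$ \emph{helpful} if it is non-critical and $x\notin S\sd M$. The endpoints of a helpful edge are on the same side of $M$, and only $v$ lies in $S\sd M$. So a helpful edge crosses $S$ and does not cross $S\sd Y$.

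Because $\Gamma$ is simple, at most $K$ edges at $v$ lead into $S\sd M$. Hence $v$ has at least $2b_\Gamma(v)+2K$ helpful edges, and at most $b_\Gamma(v)+K$ other edges in $H$. The edges between $v$ and $V\setminus Y$ therefore lower the value of the cut by at least $b_\Gamma(v)+K$. Summing over $v\in Y$ gives the lemma.
\end{proof}

Call an edge $xy$ of $\Gamma$ \emph{light} if $\lambda_\Gamma(x,y)<\kappa$. \emph{Every light edge is critical.} To see this, let $S$ be a minimum $x$-$y$ cut. Then $\delta_\Gamma(S)<\kappa\le W$. Since $\kappa\le K/2$, the rounding moves no vertex, and so $S$ is a witness.

The second lemma says that light edges are the only reason why a cut can be small in a sample but large in the graph. It is a standard consequence of Lemma~\ref{lem:projections}.

\begin{lemma}\label{lem:sample}
Let $Q$ be the set of light edges of $\Gamma$, and let $\Gamma'$ contain each edge of $\Gamma$ independently with probability $1/2$. With probability at least $1-n^{-8}$, both of the following hold.
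\begin{enumerate}
\item[(a)] Every cut $S$ satisfies $\delta_\Gamma(S)\le\max\{\kappa,\;2\delta_Q(S),\;8\delta_{\Gamma'}(S)\}$.
\item[(b)] Every vertex $v$ satisfies $\deg_Q(v)\le4\big(b_{\Gamma'}(v)+K\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), consider a cut $S$ whose value $c=\delta_\Gamma(S)$ exceeds both $\kappa$ and $2\delta_Q(S)$. Let $\alpha=\lceil c/\kappa\rceil\ge2$, and let $P$ be the $\kappa$-projection of $S$. Then $|P|>c/2\ge\alpha\kappa/4$. By Theorem~\ref{thm:chernoff}, the probability that fewer than $|P|/4$ edges of $P$ are in $\Gamma'$ is at most $e^{-|P|/16}\le e^{-\alpha\kappa/64}\le n^{-8\alpha}$. This event depends only on $P$. By Lemma~\ref{lem:projections}, the probability that it occurs for some such cut is at most $\sum_{\alpha\ge2}n^{2\alpha}n^{-8\alpha}\le n^{-11}$. If it does not occur, then $\delta_{\Gamma'}(S)\ge|P|/4\ge c/8$.

For (b), we may assume $\deg_Q(v)\ge4K$. By Theorem~\ref{thm:chernoff}, at least a quarter of the edges of $Q$ at $v$ are in $\Gamma'$, except with probability $e^{-K/4}\le n^{-50}$. These edges are also light in $\Gamma'$, and hence critical in $\Gamma'$. A union bound over $v$ finishes the proof.
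\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:certificate}]
The graph $G_L$ is empty except with probability $n^22^{-L}\le n^{-8}$. Assume that it is empty, and that the conclusions of Lemma~\ref{lem:sample} hold for $(\Gamma,\Gamma')=(G_j,G_{j+1})$ for all $0\le j<L$. The rest of the argument is deterministic.

Let $H$ be as in the statement, and let $S$ be a minimum $s$-$t$ cut of $H$. If $\delta_H(S)>w$ there is nothing to prove, so suppose that $\delta_H(S)\le w$. For $j=L,L-1,\dots,0$ we construct a set $Y_j\subseteq V\setminus\{s,t\}$ such that
\begin{equation}\label{eq:induction}
|Y_j|\le\frac{4(L-j)W}{K}
\qquad\text{and}\qquad
\delta_{G_j}(S\sd Y_j)+\sum_{v\in Y_j}\big(b_{G_j}(v)+K\big)\le\delta_H(S).
\end{equation}
For $j=0$, this gives an $s$-$t$ cut $S\sd Y_0$ whose value in $G$ is at most $\delta_H(S)$. Then $\lambda_G(s,t)\le\lambda_H(s,t)$, as desired.

Since $G_L$ is empty, we can take $Y_L=\emptyset$. Suppose that $Y_{j+1}$ has been constructed, and put $S'=S\sd Y_{j+1}$. We first show that $S'$ is small in $G_j$. Let $Q$ be the set of light edges of $G_j$. These edges are critical in $G_j$, so $Q\subseteq H$. By Lemma~\ref{lem:sample}(b) and \eqref{eq:induction},
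\[
\delta_Q(S')\le\delta_Q(S)+\sum_{v\in Y_{j+1}}\deg_Q(v)\le w+4\sum_{v\in Y_{j+1}}\big(b_{G_{j+1}}(v)+K\big)\le5w .
\]
We also have $\delta_{G_{j+1}}(S')\le w$ by \eqref{eq:induction}. Lemma~\ref{lem:sample}(a) now gives $\delta_{G_j}(S')\le\max\{\kappa,10w\}\le W$.

Let $M=\maj_{G_j}(S')$. By definition, every edge of $G_j$ that crosses $M$ is critical in $G_j$. By \eqref{eq:few},
\[
|S\sd M|\le|Y_{j+1}|+\frac{4W}{K}\le\frac{4(L-j)W}{K}\le K .
\]
Apply Lemma~\ref{lem:repair} to $S$ and $M$, with the padded subgraph $H\cap G_j$ of $G_j$, and let $Y_j$ be the resulting set. It is a subset of $S\sd M$, so it obeys the size bound in \eqref{eq:induction}. It avoids $s$ and $t$, because these vertices are complete. Finally, the second inequality in \eqref{eq:induction} follows from Lemma~\ref{lem:repair}, since $\delta_{H\cap G_j}(S)\le\delta_H(S)$.
\end{proof}

\section{The Lower Bound}

We reduce from the Index problem. Alice holds a uniformly random $x\in\{0,1\}^N$, Bob holds an independent uniformly random position $\sigma$, and Bob must output $x_\sigma$ after one message from Alice. Success probability $0.6$ requires a message of $\Omega(N)$ bits, even with public randomness \cite{KNR99}. As in the lower bounds of Chakrabarti, Cormode and McGregor \cite{CCM16}, the players use public randomness to split the stream between them.

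\subsection{The Hard Graphs}

Let $r=10^6$, and let $d\ge2$ be even. A \emph{block} has an entry $p$, an exit $q$, and $d$ layers $V_1,\dots,V_d$. Each layer has $d$ vertices, which are grouped into $d/2$ ordered pairs. The block has two kinds of edges.
\begin{itemize}
\item For each $i<d$, each pair $(a,a')$ in $V_i$ and each pair $(b,b')$ in $V_{i+1}$, there is a \emph{switch} that encodes one bit. Bit $1$ gives the edges $ab$ and $a'b'$. Bit $0$ gives the edges $ab'$ and $a'b$.
\item A \emph{link} is a path of length two through a private middle vertex. Every vertex in a layer has $r$ \emph{standard} links from $p$ and $r$ standard links to $q$. Each vertex of $V_1$ has $d/2$ further links from $p$, and each vertex of $V_d$ has $d/2$ further links to $q$.
\end{itemize}
For the analysis, orient the links away from $p$ and towards $q$, and orient the switch edges from $V_i$ to $V_{i+1}$. Whatever the bits are, every vertex other than $p$ and $q$ has equal in-degree and out-degree. The out-degree of $p$ is $F=(r+1/2)d^2$, and the block has $d^2+2F+2\le4F$ vertices.

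Set $w_0=8(4r+2)$, and let $d$ be the largest even number with $F\le w/8$, so that $d=\Theta(\sqrt w)$. Take $B=\lfloor n/(4F)\rfloor$ blocks, and identify the exit of each with the entry of the next. Let $s$ be the first entry and $t$ the last exit, and add isolated vertices to reach $n$ vertices. The resulting graph is simple, and its number of switches is
\[
N=B(d-1)d^2/4=\Omega(n\sqrt w).
\]

Consider a switch $\sigma$ on the pairs $(a,a')$ and $(b,b')$. Its \emph{left candidates} are the $r$ edges incident to $a$ in the standard links from $p$ to $a$. Its \emph{right candidates} are the $r$ edges incident to $b$ in the standard links from $b$ to $q$.

\begin{lemma}\label{lem:gadget}
Delete one left candidate and one right candidate of $\sigma$. Then $\lambda(s,t)=F-1$ if the bit of $\sigma$ is $1$, and $\lambda(s,t)=F-2$ otherwise.
\end{lemma}

\begin{proof}
The blocks are joined at cut vertices, so $\lambda(s,t)$ is the minimum of $\lambda(p,q)$ over the blocks. For a $p$-$q$ cut $S$ of a block, let $\mathrm{out}(S)$ and $\mathrm{in}(S)$ count the edges oriented out of and into $S$. The value of the cut is $(\mathrm{out}(S)-\mathrm{in}(S))+2\,\mathrm{in}(S)$, and the first term is the sum over $S$ of out-degree minus in-degree. In an untouched block this term is $F$, so $\lambda(p,q)=F$.

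In the block of $\sigma$, we may also delete the remaining edge of each broken link, since it lies on no $p$-$q$ path. Now $p$ has out-degree $F-1$, the vertex $a$ has lost an incoming edge, and $b$ has lost an outgoing edge. Hence every $p$-$q$ cut $S$ has value
\[
F-1+\mathbf 1[a\in S]-\mathbf 1[b\in S]+2\,\mathrm{in}(S).
\]
The cut $\{p\}$ has value $F-1$. A cut has smaller value exactly when $b\in S$, $a\notin S$ and $\mathrm{in}(S)=0$, and its value is then $F-2$. If $ab$ is an edge, these three conditions are incompatible. If it is not, there is no directed path from $a$ to $b$, because they lie in consecutive layers. The set of vertices with a directed path to $b$ (including $b$) is then a $p$-$q$ cut that satisfies all three.
\end{proof}

\subsection{The Reduction}

Give each edge an independent uniform timestamp in $[0,1]$, and call it \emph{late} if the timestamp exceeds $1-\eta$, where $\eta=1/100$. Bob will control only the late edges, so he can delete only a late candidate. The next lemma shows that this looks almost the same as deleting a uniformly random candidate.

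\begin{lemma}\label{lem:hide}
Draw $r$ independent uniform timestamps, and let $J$ be a uniformly random late index (with $J=\bot$ if there is none). The joint law of $J$ and the timestamps is within total variation distance $1/200$ of the following \emph{ideal} law: $J$ is uniform in $\{1,\dots,r\}$, its timestamp is uniform among late values, and the other timestamps are independent and uniform in $[0,1]$.
\end{lemma}

\begin{proof}
Let $\ell$ be the number of late timestamps. Under the ideal law, the vector of timestamps has density $\ell/(\eta r)$ with respect to the uniform law. Given this vector, $J$ is a uniformly random late index under both laws. The distance is therefore $\frac12\ex|\ell/(\eta r)-1|$, where $\ell$ is binomial with mean $\eta r$ and variance at most $\eta r$. This is at most $1/(2\sqrt{\eta r})=1/200$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
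Identify the $N$ positions with the switches. Each switch has two \emph{slots}, one for its edge at $a$ and one for its edge at $a'$. Using public randomness, the players give an independent uniform timestamp to every slot and to every link edge. They also draw a public uniform string $y\in\{0,1\}^N$. A switch is \emph{exposed} if at least one of its slots is late. Let $x'$ agree with $y$ on the exposed switches and with $x$ on the others, and consider the graph with bits $x'$. Note that $x'$ is uniform and independent of $\sigma$ and of the timestamps.

Alice knows $x'$. She runs the streaming algorithm on all edges that are not late, in order of their timestamps, and sends its memory to Bob. Bob knows all late edges, because each belongs to a link or to an exposed switch. He deletes a uniformly random late left candidate of $\sigma$ and a uniformly random late right candidate of $\sigma$. (If one of them does not exist, he guesses.) He feeds the other late edges to the algorithm in order of their timestamps, and he answers $1$ if and only if it outputs $F-1$.

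Condition on $x'$ and $\sigma$. The two groups of candidates are disjoint and have independent timestamps. Replacing the law of each group by the ideal law of Lemma~\ref{lem:hide} therefore changes the probability of any event by at most $1/100$. Under the ideal laws, once we condition on the two deleted edges, all remaining timestamps are independent and uniform. The algorithm then sees a uniformly random order of a fixed simple graph with $\lambda(s,t)\le F\le w$. By Lemma~\ref{lem:gadget}, Bob's answer equals $x'_\sigma$ with probability at least $2/3$.

In the real protocol, Bob thus outputs $x'_\sigma$ with probability at least $2/3-1/100$. The switch $\sigma$ is exposed with probability at most $2/100$, and otherwise $x'_\sigma=x_\sigma$. So the protocol succeeds with probability at least $2/3-3/100>0.6$, and the memory must have $\Omega(N)=\Omega(n\sqrt w)$ bits.
\end{proof}

The same proof shows that our algorithms cannot be extended to multigraphs. Use a single block with only two layers, each of width $d=\Theta(n)$, and replace every link by a single edge, so that links become parallel edges. There are now $\Omega(n^2)$ switches on $2d+2$ vertices, and the lower bound becomes $\Omega(n^2)$ bits.

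\section{Open Problems}

We have shown that exact cuts and flows of value at most $w$ have space complexity $\widetilde\Theta(n\sqrt w)$ in one random-order pass over a simple graph. Measured in bits, Theorems~\ref{thm:tree} and~\ref{thm:lower} differ by a factor of $O(\log^2 n)$. Do $O(n^{3/2})$ bits suffice for a Gomory--Hu tree?

The complexity of approximation is less clear. Cut sparsifiers and Theorem~\ref{thm:tree} give a $(1+\epsilon)$-approximation of $\lambda_G(s,t)$ in space $\Ot(\min\{n/\epsilon^2,\,n^{3/2}\})$. For small $\epsilon\ge1/n$, Theorem~\ref{thm:lower} with $w=\Theta(1/\epsilon)$ gives a lower bound of $\Omega(n/\sqrt\epsilon)$. What is the right dependence on $\epsilon$ in random order?

\end{document}
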